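\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Finiteness of spatial central configurations]
{Finiteness of spatial central configurations for rapidly decreasing masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any number of bodies, we prove that the Newtonian $n$-body problem in
$\bR^3$ has finitely many central configurations up to similarity when four of
the masses are arbitrary and the others decrease fast enough. For every $n$ we
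also obtain a nonempty open set of masses for which finiteness holds in all
dimensions. The main step is a solution of the finiteness problem for the
restricted $(n+1)$-body problem: any number of primaries, with any positive
masses, have finitely many libration points up to the isometries that fix each
primary.
\end{abstract}

\maketitle

\section{Introduction}

Let $x_1,\dots,x_n$ be distinct points of $\bR^d$ with positive masses
$m_1,\dots,m_n$ and center of mass $c$. They form a central configuration if
there is a $\lambda>0$ such that
\begin{equation}\label{eqCC}
\sum_{j\neq i} m_j\frac{x_i-x_j}{|x_i-x_j|^3}=\lambda(x_i-c),\qquad i=1,\dots,n.
\end{equation}
The question whether there are finitely many central configurations up to
similarity goes back to J.~Chazy \cite{Ch18} and A.~Wintner \cite{Wi41}. Its
planar case is the sixth problem in the list of S.~Smale \cite{Sm98}. An example
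of G.~Roberts \cite{Ro99} shows that the answer is negative if one allows a
negative mass.

\vskip 2mm

Finiteness for four bodies was proved by M.~Hampton and R.~Moeckel \cite{HM06}.
For five bodies with masses outside a proper algebraic subset it is due to
A.~Albouy and V.~Kaloshin \cite{AK12} in the plane, and to R.~Moeckel
\cite{Mo01} and M.~Hampton and A.~Jensen \cite{HJ11} in space. For arbitrary $n$,
F.~R.~Moulton \cite{Mo10} counted the collinear configurations, and \cite{Mo01}
treats those of dimension $n-2$ for generic masses. The work closest to ours is
that of Z.~Xia \cite{Xi91}, who counted the planar central configurations for an
open set of masses by adding small bodies one at a time. To our knowledge, for
large $n$ finiteness in $\bR^3$ has not been established for any choice of masses.

\vskip 2mm

Our aim is to prove finiteness in space for an arbitrary number of bodies. We
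will show in Theorem \ref{thmSpace} that there are universal positive integers
$e_4,e_5,\dots$ such that the number of central configurations in $\bR^3$ is
finite whenever $m_1\geq\dots\geq m_n>0$ and
$$
\frac{m_{k+1}}{m_1}\leq\Big(\frac{m_k}{2m_1}\Big)^{e_k}\qquad\text{for }4\leq k<n.
$$
No genericity is assumed. In Theorem \ref{thmAll} we obtain, for each $n$, a
nonempty open set of masses for which finiteness holds in every dimension. These
are partial answers to the question of Chazy and Wintner: we do not settle it for
all masses, nor for generic masses.

\vskip 2mm

As in Xia's work, the bodies are added one at a time. A body whose mass tends to
zero approaches a libration point of the others, so one has to know that these
points are isolated. For three primaries in the plane this was proved by
J.~Kulevich, G.~Roberts and C.~Smith \cite{KRS09}. We prove it in Theorem
\ref{thmRestricted} for any number of primaries, any positive masses and any
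dimension. The libration points may be degenerate, so the implicit function
theorem does not suffice for the induction. We show instead that they are
isolated among the complex solutions, a property that survives perturbation.

\vskip 2mm

The idea of following a complex curve of solutions to infinity is taken from
\cite{HM06} and \cite{AK12}, and the latter also exploits the constancy of the
potential along the curve. In those papers the possible cancellations at infinity
are examined case by case. We avoid this by using the classical lift of Euclidean
space to a Lorentzian light cone. The signature of the quadratic form will force
a certain vector-valued function on the curve to have no poles.

\section{Basics on central configurations}

Set $r_{ij}=|x_i-x_j|$ and $s_{ij}=r_{ij}^2$. After a unique rescaling we may
assume that $\lambda=\sum m_i$. Then \eqref{eqCC} becomes
\begin{equation}\label{eqNorm}
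\sum_{j\neq i} m_j(1-r_{ij}^{-3})(x_i-x_j)=0,\qquad i=1,\dots,n.
\end{equation}
All central configurations will be normalized in this way, so their similarity
classes correspond bijectively to their distance vectors $r=(r_{ij})$. The
dimension of a configuration is the dimension of its affine span.

\vskip 2mm

Let $V(x)\subseteq\bR^n$ be the space of vectors $(f(x_1),\dots,f(x_n))$, where
$f$ is an affine function. Let $A$ be the matrix given by
$$
(A\zeta)_i=\sum_{j\neq i} m_j(1-r_{ij}^{-3})(\zeta_i-\zeta_j).
$$
It is symmetric with respect to the inner product $\sum m_i\zeta_i\zeta_i'$, and
\eqref{eqNorm} says that $V(x)\subseteq\ker A$. We call a central configuration
\emph{regular} if $V(x)=\ker A$. The next lemma is a consequence of a theorem of
C.~Conley (see \cite{Pa87}); we include the short argument.

\begin{lemma}\label{lemConley}
Every collinear central configuration is regular.
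\end{lemma}

\begin{proof}
Assume that $x_1<\dots<x_n$ and let $\zeta\in\ker A$. After subtracting a multiple
of $x$, we may assume that $\zeta$ is nondecreasing and that $\zeta_i=\zeta_{i+1}$
for some $i$. Then
$$
0=(A\zeta)_{i+1}-(A\zeta)_i
 =\sum_{j\neq i,i+1} m_j\,(r_{ij}^{-3}-r_{i+1,j}^{-3})(\zeta_i-\zeta_j).
$$
Each summand is nonnegative and vanishes only if $\zeta_j=\zeta_i$. So $\zeta$ is
constant.
\end{proof}

We need a version of M.~Shub's compactness lemma \cite{Sh71} in which one mass may
tend to zero.

\begin{lemma}\label{lemCompact}
Let $x^\nu$ be central configurations of $n\geq 2$ bodies in $\bR^d$ with positive
masses $m^\nu$. Assume that $m^\nu\to m$, where $m_1,\dots,m_{n-1}>0$ and
$m_n\geq0$. After translations, a subsequence of $x^\nu$ converges to a
configuration of $n$ distinct points satisfying \eqref{eqNorm} for the masses $m$.
\end{lemma}

\begin{proof}
Suppose that a slab of width greater than $1$ separates a central configuration
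into two nonempty groups. Multiply \eqref{eqNorm} by $m_i$ and sum over one group.
The internal terms cancel, and the remaining terms all point to the same side of
the slab. This is impossible, so the diameter is at most $n-1$.

Taking the scalar product of \eqref{eqNorm} with $m_ix_i$ and summing gives
$\sum_{i<j}m_im_j/r_{ij}=\sum_{i<j}m_im_js_{ij}$. Hence the distances between the
first $n-1$ bodies stay away from zero. The last body can therefore approach at
most one of them. If it did, its equation in \eqref{eqNorm} would have exactly one
unbounded term.
\end{proof}

\subsection{The complex equations}
Taking the scalar product of \eqref{eqNorm} with $2(x_i-x_k)$ we get the
unsymmetrized form of the equations of A.~Albouy and A.~Chenciner \cite{AC98}:
$$
g_{ik}:=\sum_{j\neq i} m_j(1-r_{ij}^{-3})(s_{ij}+s_{ik}-s_{jk})=0,
\qquad 1\leq i,k\leq n.
$$
Here $s_{ii}=0$. Let $G$ be the Gram matrix, with entries
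$(s_{1i}+s_{1j}-s_{ij})/2$ for $2\leq i,j\leq n$. For any $m\in\bC^n$ set
$$
\cX_d(m)=\big\{r\in(\bC^*)^{\binom n2}\ \big|\ g_{ik}=0\text{ for all }i,k,\ \
\rk G\leq d\big\}.
$$
These are the fibers of an algebraic family over $\bC^n$. By Chevalley's
semicontinuity theorem \cite[13.1.3]{EGA}, we have:

\vskip 2mm

$(\ast)$ The points $(m,r)$ such that $r$ is isolated in $\cX_d(m)$ form a Zariski
open subset of the total space of the family.

\vskip 2mm

For $n\geq2$, let $\cF_{n,d}\subseteq\bR^n_{>0}$ be the set of masses $m$ such that
the distance vector of every central configuration in $\bR^d$ is an isolated point
of $\cX_d(m)$. No condition is imposed on the other points of $\cX_d(m)$.

\begin{lemma}\label{lemF}
The set $\cF_{n,d}$ is open and semialgebraic. For $m\in\cF_{n,d}$ there are
finitely many central configurations in $\bR^d$ up to similarity.
\end{lemma}

\begin{proof}
Openness follows from $(\ast)$ and Lemma \ref{lemCompact}, and semialgebraicity
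from $(\ast)$ and the Tarski--Seidenberg theorem. For $m\in\cF_{n,d}$, the distance
vectors of the central configurations form a discrete set, which is compact by
Lemma \ref{lemCompact}.
\end{proof}

\section{Lorentzian approach to the restricted problem}

In this section $a_1,\dots,a_n$ are any distinct points of $\bR^d$, with positive
masses $m_1,\dots,m_n$. They need not form a central configuration. A
\emph{libration point} is a point $x\neq a_1,\dots,a_n$ such that
\begin{equation}\label{eqLib}
\sum_{i=1}^n y_i(x-a_i)=0,\qquad\text{where } r_i=|x-a_i|,\quad
y_i=m_i(1-r_i^{-3}).
\end{equation}
This is equation \eqref{eqNorm} for an additional body of mass zero. Any other
value of $\lambda>0$ reduces to this one by scaling.

\vskip 2mm

Identify the affine span of the $a_i$ with $\bR^e$, and put $V=V(a)$ and
$s_i=r_i^2$. We say that $s\in\bC^n$ is \emph{consistent} if
$s-(|a_i|^2)_i\in V\otimes\bC$, that is, if
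$$
s_i=|a_i|^2-2\,\xi\cdot a_i+\tau
$$
for some $(\xi,\tau)\in\bC^e\times\bC$. The dot denotes the complex bilinear
product. The pair $(\xi,\tau)$ is an affine function of $s$, and we set
$t=\tau-\xi\cdot\xi$. For a real point $x$, the vector $\xi$ is its projection to
$\bR^e$ and $t$ is its squared distance to $\bR^e$. Consider the function
$$
\Phi=\sum_{i=1}^n m_i\Big(\frac{s_i}{2}+\frac1{r_i}\Big),\qquad
d\Phi=\frac12\sum_{i=1}^n y_i\,ds_i .
$$

\begin{remark}\label{remConvex}
On the convex set of consistent vectors with positive entries, $\Phi$ has a
positive definite Hessian with respect to $(\xi,\tau)$. Its critical points are
given by the equations $\sum y_iv_i=0$ for $v\in V$, which we abbreviate
$y\perp V$. So there is at most one critical point, and it is a nondegenerate
solution of these equations.
\end{remark}

Let $Z\subseteq(\bC^*)^n$ be the set of $r$ such that $s$ is consistent and
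\begin{equation}\label{eqZ}
\sum_{i=1}^n y_i\,(s_i+s_k-|a_i-a_k|^2)=0,\qquad k=1,\dots,n.
\end{equation}
It contains the distance vector of every libration point.

\begin{proposition}\label{propIsolated}
Every point of $Z$ with positive real coordinates is isolated in $Z$.
\end{proposition}

\begin{proof}
On $E=\bR\times\bR^e\times\bR$ consider the bilinear form
$$
\langle(\alpha,\xi,\tau),(\alpha',\xi',\tau')\rangle
=\alpha\tau'+\alpha'\tau-2\,\xi\cdot\xi' .
$$
It has signature $(1,e+1)$, and we extend it bilinearly to $E\otimes\bC$. Set
$$
P_i=(1,a_i,|a_i|^2),\qquad Q=(0,0,1),\qquad X=(1,\xi,\tau),\qquad
Y=\sum_i y_iP_i .
$$
Then $\langle P_i,P_k\rangle=|a_i-a_k|^2$, $\langle X,P_i\rangle=s_i$,
$\langle X,X\rangle=2t$ and $\langle Q,P_i\rangle=\langle Q,X\rangle=1$. Put
$$
\sigma=\langle Y,Q\rangle=\sum_i y_i,\qquad
\rho=\langle Y,X\rangle=\sum_i y_is_i .
$$
Equations \eqref{eqZ} say that $\sigma X+\rho Q-Y$ is orthogonal to every $P_k$.
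It is also orthogonal to $Q$. Since $Q$ and the $P_k$ span $E$, on $Z$ we have
\begin{equation}\label{eqY}
Y=\sigma X+\rho Q .
\end{equation}
Pairing \eqref{eqY} with $X$ gives $\sigma t=0$.

\vskip 2mm

Suppose that an irreducible algebraic curve $C\subseteq Z$ passes through a point
with positive coordinates. One of $\sigma$ and $t$ vanishes identically on $C$.
By \eqref{eqY} we get $2\,d\Phi=\langle Y,dX\rangle=\sigma\,dt=0$ on $C$, so $\Phi$
is constant there. Note also that
\begin{equation}\label{eqRho}
\rho=2\Phi-3U,\qquad\text{where } U=\sum_i m_i/r_i .
\end{equation}
We regard all these quantities as meromorphic functions on the smooth projective
model $\overline C$ of $C$.

\vskip 2mm

{\bf Claim:} $Y$ has no poles on $\overline C$.

\vskip 2mm

Assume that $Y$ has a pole of order $q>0$ at a point $p$, and let $Y_0\neq0$ be its
leading coefficient in a local parameter. Let $I$ be the set of indices $i$ such
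that $r_i$ vanishes at $p$, and let $H\subseteq E$ be the real span of the $P_i$
with $i\in I$. For $i\notin I$ the functions $1/r_i$ and $y_i$ are regular at $p$.
So $I\neq\emptyset$, and $Y_I=\sum_{i\in I}y_iP_i$ has the same polar part as $Y$.
In particular $Y_0\in H\otimes\bC$.

Choose a basis of $H$ among the $P_i$ with $i\in I$. The coordinates of $Y_I$ in
this basis have poles of order at most $q$, while $\langle P_i,X\rangle=s_i$
vanishes at $p$ for $i\in I$. Therefore
$$
\langle Y_I,X\rangle=\sum_{i\in I}m_i(s_i-1/r_i)
$$
has pole order less than $q$. This function differs from $-U$ by a function that
is regular at $p$. By \eqref{eqRho}, the pole order of $\rho$ is less than $q$ as
well. The pole order of $\sigma=\langle Y,Q\rangle$ is at most $q$. Hence, for
$k\in I$, the function $\langle Y,P_k\rangle=\sigma s_k+\rho$ has pole order less
than $q$. This means that $Y_0$ is orthogonal to $H\otimes\bC$.

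If $I$ contains two indices $i\neq k$, then $H$ contains the vector $P_i+P_k$,
whose square is positive. The orthogonal complement of this vector in $E$ is
negative definite. So the form is nondegenerate on $H$, and hence on
$H\otimes\bC$. This gives $Y_0=0$, a contradiction.

If $I=\{k\}$, then $Y_0$ is a nonzero multiple of $P_k$, so $\sigma$ has a pole of
order exactly $q$. Thus $X=(Y-\rho Q)/\sigma$ is regular at $p$, and so are all the
$s_i$. Then $m_k/r_k$ is the only term of $\Phi$ with a pole at $p$. This is
impossible because $\Phi$ is constant, and the claim is proved.

\vskip 2mm

By the claim, $Y$ is constant on $C$, and so is $\sigma$. If $\sigma\neq0$, then
$\xi$ is constant by \eqref{eqY}, and $\tau=\xi\cdot\xi$ because $t=0$. So $s$ is
constant on $C$, which is absurd. If $\sigma=0$, then \eqref{eqY} gives
$\sum y_i=0$ and $\sum y_ia_i=0$. That is, $y\perp V$ along $C$. By Remark
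\ref{remConvex}, the positive point of $C$ is a nondegenerate solution of these
holomorphic equations, so it is an isolated one. This is again a contradiction.
\end{proof}

\begin{remark}
The vectors $P_i$ with $i\in I$ may be linearly dependent, as happens for four
points on a circle. The poles of the individual $y_i$ may then cancel. The proof
does not exclude such cancellations. It shows that they must remove the whole
polar part of $Y$.
\end{remark}

\begin{theorem}\label{thmRestricted}
Let $a_1,\dots,a_n\in\bR^d$ be distinct points with positive masses, whose affine
span has dimension $e$. There are at most $4^{n+e}$ libration points in the span.
Those outside the span, if there are any, form a single orbit under the isometries
of $\bR^d$ that fix every $a_i$.
\end{theorem}

\begin{proof}
A libration point in the span gives a solution $(x,u)\in\bC^e\times\bC^n$ of
$$
u_i^2\,(x-a_i)\cdot(x-a_i)=1\quad(1\leq i\leq n),\qquad
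\sum_i m_i(1-u_i^3)(x-a_i)=0,
$$
with $u_i=1/r_i$. The complex solutions of this system map continuously and
injectively to $Z$. By Proposition \ref{propIsolated}, those with positive $u$ are
isolated. The system consists of $n+e$ equations of degree four, so B\'ezout's
inequality gives the bound.

For a libration point outside the span, the normal component of \eqref{eqLib}
gives $\sum y_i=0$, and then $y\perp V$. Its distances to the $a_i$ are therefore
uniquely determined, by Remark \ref{remConvex}.
\end{proof}

\section{Central configurations and small masses}

We now add a body of small positive mass to a system of $n\geq2$ bodies. The
following proposition is the inductive step in both of our finiteness theorems.

\begin{proposition}\label{propStep}
Let $m\in\cF_{n,d}$. Assume that every central configuration in $\bR^d$ with
masses $m$ is regular or has dimension at least $d-1$. Then $(m,0)$ has a
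neighborhood in $\bR^{n+1}$ whose points with positive coordinates all belong to
$\cF_{n+1,d}$.
\end{proposition}

\begin{proof}
Otherwise there are positive masses $m^\nu\to(m,0)$ and central configurations
$x^\nu$ in $\bR^d$ whose distance vectors are not isolated in $\cX_d(m^\nu)$. By
Lemma \ref{lemCompact} we may assume that $x^\nu\to(a,x)$, where $a$ is a central
configuration with masses $m$ and $x$ is a libration point of $a$. By $(\ast)$, it
is enough to show that the distance vector $r^0$ of $(a,x)$ is isolated in
$\cX_d(m,0)$.

Let $r\in\cX_d(m,0)$ be close to $r^0$. Since the last mass is zero, the
coordinates $r_{ij}$ with $i,j\leq n$ form a point of $\cX_d(m)$. As
$m\in\cF_{n,d}$, they are equal to $|a_i-a_j|$. Put $r_i=r_{i,n+1}$ and
$s_i=r_i^2$. The equations $g_{n+1,k}=0$ are precisely \eqref{eqZ}. If $s$ is
consistent, then Proposition \ref{propIsolated} gives $r=r^0$. It remains to check
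consistency in the two cases.

Suppose that $a$ is regular, and write $s_i=|a_i|^2+\zeta_i$. We have
$$
s_{ij}+s_i-s_j=2\,a_i\cdot(a_i-a_j)+\zeta_i-\zeta_j .
$$
Since $a$ is central, the equations $g_{i,n+1}=0$ reduce to $A\zeta=0$. Hence
$\zeta\in V(a)\otimes\bC$.

Suppose that $a$ has dimension $e\geq d-1$, and put $a_1$ at the origin. The Gram
matrix of $r$ is obtained by bordering the Gram matrix $G(a)$ with the vector
$\beta_i=(|a_i|^2+s_1-s_i)/2$, $2\leq i\leq n$. If $\beta$ were not in the column
space of $G(a)$, the bordered matrix would have rank $e+2>d$. So
$\beta_i=\xi\cdot a_i$ for some $\xi\in\bC^e$, and $s$ is consistent.
\end{proof}

\subsection{The case $n\leq 4$}
We will use the following result, which is established in the proof of
\cite[Thm.~1]{HM06}. Put $S_{ij}=r_{ij}^{-3}-1$.

\begin{theorem}[Hampton--Moeckel]\label{thmHM}
For any four positive masses, the equations $g_{ij}+g_{ji}=0$, $1\leq i<j\leq4$,
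together with the Dziobek equations $S_{12}S_{34}=S_{13}S_{24}=S_{14}S_{23}$, have
finitely many solutions in $(\bC^*)^6$.
\end{theorem}

\begin{lemma}\label{lemFour}
For $2\leq n\leq4$ we have $\cF_{n,3}=\bR^n_{>0}$.
\end{lemma}

\begin{proof}
Let $a$ be a central configuration of dimension $e$. We first check that it is
regular. This is clear if $e=n-1$, and it is Lemma \ref{lemConley} if $e=1$. If
$n=4$ and $e=2$, it holds because four equidistant points cannot be coplanar, so
that $A\neq0$.

For any $r\in\cX_3(m)$, the equations $g_{ik}-g_{i1}=0$ say that the vectors
$(s_{jk}-s_{j1})_j$ lie in $\ker A$. So do the constant vectors, and therefore
$\dim\ker A\geq\rk G+1$. If $r$ is close to the distance vector of $a$, then
$\rk G\geq e$ and $\dim\ker A\leq e+1$, so both are equalities.

If $e=n-1$, then $A=0$ and $r_{ij}^3=1$ for all $i\neq j$. If $n=4$ and $e=2$, then
the symmetric matrix $(m_iA_{ij})$ has rank one. This gives the Dziobek equations,
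and Theorem \ref{thmHM} applies. If $e=1$, order the bodies so that
$0=a_1<\dots<a_n$. Then $r_{ij}=x_j-x_i$ for $i<j$, where $x\in\bC^n$ is close to
$a$, $x_1=0$ and $Ax=0$. So $x$ is a critical point of
$\sum_{i<j}m_im_j(r_{ij}^2/2+1/r_{ij})$. The Hessian of this function of
$x_2,\dots,x_n$ is positive definite at $a$, whence $x=a$. In all cases the
distance vector of $a$ is isolated.
\end{proof}

\subsection{The case $d=3$}

\begin{theorem}\label{thmSpace}
There are positive integers $e_4,e_5,\dots$ with the following property. Let
$m_1\geq\dots\geq m_n>0$ satisfy
\begin{equation}\label{eqDecay}
\frac{m_{k+1}}{m_1}\leq\Big(\frac{m_k}{2m_1}\Big)^{e_k}\qquad\text{for }4\leq k<n.
\end{equation}
Then there are finitely many central configurations in $\bR^3$ up to similarity.
The same holds for all masses in a neighborhood of $m$.
\end{theorem}

\begin{proof}
Multiplying all masses by a constant does not change the equations, so we take
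$m_1=1$. Let $K_n$ be the set of nonincreasing positive mass vectors with $m_1=1$
that satisfy \eqref{eqDecay}. By Lemma \ref{lemF}, it is enough to choose the
exponents so that $K_n\subseteq\cF_{n,3}$. For $n\leq4$ this is Lemma
\ref{lemFour}.

Assume that $n\geq4$, that $e_4,\dots,e_{n-1}$ have been chosen and that
$K_n\subseteq\cF_{n,3}$. For $0<\delta\leq1$, let $h(\delta)$ be the supremum of the
numbers $\eta\in[0,1]$ such that
$$
(m,\ep)\in\cF_{n+1,3}\quad\text{for all }m\in K_n\text{ with }m_n\geq\delta
\text{ and all }0<\ep<\eta .
$$
A central configuration in $\bR^3$ has dimension at least $2$ or else is regular,
by Lemma \ref{lemConley}. So Proposition \ref{propStep} applies at each point of
the compact set $K_n\cap\{m_n\geq\delta\}$, and $h(\delta)>0$.

The function $h$ is nondecreasing, and it is semialgebraic by Lemma \ref{lemF}. A
positive semialgebraic function is bounded below near $0$ by a power of $\delta$
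(see \cite[Prop.~2.6.1]{BCR}). Hence there is a positive integer $e_n$ such that
$h(\delta)>(\delta/2)^{e_n}$ on $(0,1]$. Taking $\delta=m_n$ we get
$K_{n+1}\subseteq\cF_{n+1,3}$.
\end{proof}

\begin{remark}
The proof of Theorem \ref{thmHM} is computer assisted. We use that theorem only to
start the induction at four bodies. Without it, the same argument proves Theorem
\ref{thmSpace} with \eqref{eqDecay} required for $3\leq k<n$.
\end{remark}

\subsection{The general case}
In higher dimensions, Proposition \ref{propStep} requires regularity for
noncollinear configurations too. To preserve regularity in the induction we keep
track of two numbers.

\vskip 2mm

Let $a$ be a regular central configuration. An \emph{apex} of $a$ is a libration
point outside its affine span, in a Euclidean space of sufficiently large
dimension. Equivalently, it is given by a consistent vector $s$ with positive
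entries such that $y\perp V(a)$ and $t>0$. This vector is unique by Remark
\ref{remConvex}. If it exists, we write $t(a)$ for the squared height $t$ and put
$b_i=1-s_i^{-3/2}$. The vector $b$ is orthogonal to $V(a)=\ker A$ for the inner
product defined by the masses. Hence $b=A\zeta$ for some $\zeta$, and
$$
\theta(a)=\sum_i m_ib_i\zeta_i
$$
does not depend on the choice of $\zeta$. For $t>0$ and $\theta>-1$ set
$$
T(t,\theta)=(1+\theta)^{-2/3}-\frac{(1+\theta)^{-4/3}}{4t}.
$$

\begin{lemma}\label{lemApex}
Let $a$ be a regular central configuration with masses $m$. Assume that $a$ has an
apex, that $\theta(a)>-1$ and that $T(t(a),\theta(a))>0$. Let $x^\nu$ be central
configurations with positive masses $(m,\ep_\nu)$, where $\ep_\nu\to0$. Assume that
$x^\nu\to(a,x)$, where $x$ is a libration point of $a$. Then, for large $\nu$, the
configuration $x^\nu$ is regular, has the same dimension as $(a,x)$ and has an
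apex. Moreover, $\theta(x^\nu)\to\theta(a)$ and
$$
t(x^\nu)\longrightarrow
\begin{cases}
t(a)&\text{if $x$ lies in the span of $a$,}\\
T(t(a),\theta(a))&\text{otherwise.}
\end{cases}
$$
\end{lemma}

\begin{proof}
Let $A$ and $A^\nu$ be the matrices of $a$ and $x^\nu$, and let $y$ be the vector
associated with $x$ in \eqref{eqLib}. The matrices $A^\nu$ converge to the matrix
$$
A^\infty(\zeta,z)=\Big(A\zeta,\ \sum_{j\leq n}y_j(z-\zeta_j)\Big),
\qquad(\zeta,z)\in\bR^n\times\bR .
$$
If $x$ lies in the span of $a$, then $\sum y_j\neq0$. Indeed, otherwise
\eqref{eqLib} would give $y\perp V(a)$, and $x$ would have the same distances to
the $a_i$ as the apex. If $x$ is outside the span, then it is an apex and
$y\perp V(a)$. In both cases $\ker A^\infty=V(a,x)$. For large $\nu$ we therefore
have
$$
\dim\ker A^\nu\leq\dim\ker A^\infty=\dim V(a,x)\leq\dim V(x^\nu)\leq\dim\ker A^\nu .
$$
This proves the assertions on regularity and dimension.

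\vskip 2mm

Choose $B\subseteq\{1,\dots,n\}$ indexing an affine basis of the span of $a$. Put
$B'=B$ if $x$ lies in that span, and $B'=B\cup\{n+1\}$ otherwise. For large $\nu$,
restriction to $B'$ identifies $V(x^\nu)$ with $\bR^{B'}$. Let $v^{k,\nu}$,
$k\in B'$, be the basis of $V(x^\nu)$ corresponding to the standard basis. It
converges to the analogous basis of $V(a,x)$. The consistent vectors $s'$ for
$x^\nu$ are parametrized by their coordinates in $B'$. With
$b_i'=1-(s_i')^{-3/2}$, the equations for an apex of $x^\nu$ are
\begin{equation}\label{eqApex}
\sum_{i\leq n}m_ib_i'\,v_i^{k,\nu}+\ep_\nu\, b_{n+1}'\,v_{n+1}^{k,\nu}=0,
\qquad k\in B'.
\end{equation}

Suppose first that $x$ lies in the span of $a$. The left-hand sides of
\eqref{eqApex} converge, together with their derivatives, to those of the
equations for the apex of $a$. That apex is a nondegenerate solution, and its
squared distance to $x$ is positive. By the implicit function theorem there are
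solutions of \eqref{eqApex} converging to it. Their values of $t$ tend to
$t(a)>0$, so they define apexes.

\vskip 2mm

Suppose now that $x$ is an apex of $a$. Let $\zeta$ be the solution of $A\zeta=b$
that vanishes on $B$. Write $v^{n+1,\nu}=(\ell^\nu,1)$, so that $\ell^\nu$ vanishes
on $B$ and tends to zero. The first $n$ rows of $A^\nu v^{n+1,\nu}=0$ read
$$
(\overline A^{\,\nu}\ell^\nu)_i=\ep_\nu\,(b_i+o(1))(1-\ell^\nu_i),
$$
where $\overline A^{\,\nu}$ is the matrix of the first $n$ bodies of $x^\nu$. We
have $\overline A^{\,\nu}\to A$, and $A$ is injective on the vectors that vanish on
$B$. It follows that $\ell^\nu/\ep_\nu\to\zeta$. Divide the equation with $k=n+1$
in \eqref{eqApex} by $\ep_\nu$. The resulting system converges, together with its
derivatives, to
$$
\sum_{i\leq n}m_ib_i'v_i=0\quad(v\in V(a)),\qquad
\sum_{i\leq n}m_ib_i'\zeta_i+b_{n+1}'=0 .
$$
Here $(s_1',\dots,s_n')$ is consistent for $a$, and $s_{n+1}'$ is a free variable.
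This system has the solution $b_i'=b_i$ for $i\leq n$ and
$s_{n+1}'=(1+\theta(a))^{-2/3}$. Its Jacobian matrix there is block triangular with
invertible diagonal blocks. So there are again solutions of \eqref{eqApex}
converging to this one.

To find the limit of their squared heights, put $t=t(a)$. The limit solution has
the same projection to the span of $a$ as $x$, and its normal component has square
$t$. If $p$ is the coordinate of that component in the direction of the normal
component of $x$, then $s_{n+1}'=2t-2p\sqrt t$. Its squared height over the span of
$(a,x)$ is thus
$$
t-p^2=s_{n+1}'-\frac{(s_{n+1}')^2}{4t}=T(t(a),\theta(a))>0 .
$$

\vskip 2mm

In both cases, the vectors $b^\nu\in\bR^{n+1}$ of the apexes of $x^\nu$ converge,
and their first $n$ coordinates tend to $b$. Let $\zeta^\nu$ be the solution of
$A^\nu\zeta^\nu=b^\nu$ that vanishes on $B'$. Since $A^\infty$ is injective on the
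vectors that vanish on $B'$, the sequence $\zeta^\nu$ converges. The first $n$
coordinates of its limit solve $A\zeta=b$. Hence
$$
\theta(x^\nu)=\sum_{i\leq n}m_ib_i^\nu\zeta_i^\nu
+\ep_\nu\, b^\nu_{n+1}\zeta^\nu_{n+1}\longrightarrow\theta(a).\qedhere
$$
\end{proof}

\begin{theorem}\label{thmAll}
For every $N\geq2$ there is a nonempty open set of masses in $\bR^N_{>0}$ for which
the number of central configurations of all dimensions is finite up to similarity.
In this set $m_1$ and $m_2$ may be chosen arbitrarily, and each later mass may be
any sufficiently small positive number, in terms of $N$ and the preceding masses.
\end{theorem}

\begin{proof}
Every configuration of at most $N$ bodies embeds in $\bR^N$, so we take $d=N$. Put
$t_e=(e+2)/(2e+2)$. Then $t_e>1/2$ and $T(t_e,0)=t_{e+1}$. Call a central
configuration $a$ of dimension $e$ \emph{$\delta$-good} if it is regular, has an
apex, and satisfies $|\theta(a)|<\delta$ and $|t(a)-t_e|<\delta$. By continuity of
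$T$, we can choose $0<\delta_2\leq\dots\leq\delta_N=1/4$ so that
$$
|\theta|<\delta_n,\quad|t-t_e|<\delta_n\quad\Longrightarrow\quad
|T(t,\theta)-t_{e+1}|<\delta_{n+1}
$$
for all $2\leq n<N$ and $1\leq e<N$.

We choose the masses inductively so that $(m_1,\dots,m_n)\in\cF_{n,N}$ and all
central configurations with these masses are $\delta_n$-good. For $n=2$ the complex
equations give $r_{12}^3=1$. The only central configuration has $A=0$ and is
regular. Its apex completes an equilateral triangle, so $b=0$, $\theta=0$ and
$t=3/4=t_1$.

Assume that $m=(m_1,\dots,m_n)$ has been chosen, with $n<N$. By Proposition
\ref{propStep} we have $(m,\ep)\in\cF_{n+1,N}$ for all small $\ep>0$. Suppose that
there are central configurations with masses $(m,\ep_\nu)$, $\ep_\nu\to0$, that are
not $\delta_{n+1}$-good. By Lemma \ref{lemCompact}, a subsequence converges to some
$(a,x)$, where $a$ is $\delta_n$-good. Lemma \ref{lemApex} applies and shows that
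the terms of this subsequence are eventually $\delta_{n+1}$-good, a contradiction.
So any sufficiently small $m_{n+1}$ will do. The theorem now follows from Lemma
\ref{lemF}.
\end{proof}

\section{Examples}

\begin{example}
Take two primaries at distance one in $\bR^3$. Their apexes are the points at
distance one from both of them, and these form a circle of radius $\sqrt3/2$. Thus
the isometries in Theorem \ref{thmRestricted} cannot be omitted. If the primaries
are not collinear, the group of such isometries has order at most two, and the set
of all libration points in $\bR^3$ is finite.
\end{example}

\begin{example}
Consider $n$ primaries in a planar relative equilibrium. In the rotating frame, the
equilibria of a massless body in their plane are the solutions of \eqref{eqLib} in
$\bR^2$. By Theorem \ref{thmRestricted} there are at most $4^{n+2}$ of them, for
all $n\geq 2$ and all positive masses.
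\end{example}

\begin{example}
Fix any four positive masses. By Lemma \ref{lemFour} and Proposition
\ref{propStep}, the five-body problem with masses $(m_1,m_2,m_3,m_4,\ep)$ has
finitely many planar and spatial central configurations for every sufficiently
small $\ep>0$. This holds whether or not the masses lie in the exceptional sets of
\cite{AK12} and \cite{HJ11}.
\end{example}

\section{Conclusion and possible developments}

We have proved that, up to symmetry, the libration points of any system of positive
masses are isolated among the complex solutions. This allows one to add light
bodies indefinitely without creating a continuum of central configurations in
$\bR^3$, whether or not the configurations involved are degenerate.

\vskip 2mm

The method has two limitations. Light bodies of comparable masses may gather at a
single libration point, so Lemma \ref{lemCompact} does not extend to them. Moreover,
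Proposition \ref{propIsolated} uses that the primaries are real, so we get no
information on the components of $\cX_d(m)$ that contain no real configuration.
These components would have to be controlled in order to pass, by an algebraic
argument, from an open set of masses to generic masses.

\end{document}
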